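# Non-uniqueness and finite-time singularities for Maxwell–Stefan diffusion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that weak solutions of the Maxwell–Stefan system are not unique. This happens for three species with constant positive friction coefficients, in every dimension $d\ge2$. One strictly positive initial composition generates a continuum of solutions, all smooth for $t>0$ and all satisfying the entropy equality. We also show that, for smooth positive composition-dependent frictions, a smooth solution can become discontinuous in finite time and then branch into a continuum of solutions, already for $d=1$.

## 1. Introduction

The Maxwell–Stefan system for mole fractions $u_i\ge 0$ with $\sum_{i=1}^Nu_i=1$ is
$$
\partial_tu_i+\operatorname{div}J_i=0,\qquad \sum_iJ_i=0,\qquad -\nabla u_i=\sum_{k\ne i}f_{ik}\,(u_kJ_i-u_iJ_k),\tag{1}
$$
with $J_i\cdot\nu=0$ on $\partial\Omega$ and frictions $f_{ik}=f_{ki}>0$.

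A *positive weak solution* is a weak solution $u\in L^2_tH^1_x$ with values in a compact subset of the open simplex. It has $u_t\in L^2_t(H^1_x)'$, so it belongs to $C_tL^2_x$. By the chain rule it satisfies the entropy equality
$$
\frac{d}{dt}\int\sum_iu_i\log u_i=-\int\sum_{i<k}f_{ik}u_iu_k\Big|\frac{J_i}{u_i}-\frac{J_k}{u_k}\Big|^2 .\tag{2}
$$

### Known results

Local strong solutions were constructed by Bothe [2], and global weak solutions by Jüngel and Stelzer [16]. Partial regularity is proved in [6]. Bothe recently obtained global strong solutions for large regular data for additive frictions [3], for all constant ternary frictions [4], and for the affine Darken class of composition-dependent frictions [5].

Uniqueness of weak solutions has remained open. The best results are weak–strong uniqueness [15, 12], uniqueness among solutions with bounded fluxes [13], and uniqueness under special equalities between the frictions [8]. The non-uniqueness examples in [7] concern a different cross-diffusion system, which is hyperbolic–parabolic and has advection and segregated data.

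Singularities are known for general quasilinear parabolic systems when $d\ge3$ [20] and $d=2$ [17], and for linear equations with rough complex coefficients when $d=1$ [1]. To my knowledge, no singular solution of a system of the form (1) was known.

### New results

**Theorem 1 (non-uniqueness for constant frictions).** *Let $N=3$, let $\Omega\subset\mathbb R^d$ be a cube, $d\ge2$, and let $f_{12}\ne f_{13}$ be positive constants. For every sufficiently small constant $f_{23}>0$ there are $t_*>0$ and a datum $u^0$ with the following properties.*

1. *The datum depends only on $x_2$ and takes four values, all in the open simplex.*
2. *System (1) has a continuum of positive weak solutions on $[0,t_*]$ with $u(0)=u^0$.*
3. *Each of them is smooth on $\overline\Omega\times(0,t_*]$ and satisfies $|\nabla u|+|J|\le Ct^{-1/2}$.*

*One of these solutions depends only on $(x_2,t)$. The others also depend on $x_1$.*

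The number of species is minimal, since $N=2$ gives the heat equation. The hypothesis $f_{12}\neq f_{13}$ is necessary by [8]. Property 3 shows that the bounded-flux criterion of [13] cannot be relaxed to $|J|\le Ct^{-1/2}$. Reflection gives the same result on the torus. Splitting one species into identical copies gives it for every $N\ge3$.

**Theorem 2 (blow-up and branching from smooth data).** *There are $N$, positive $C^\infty$ functions $f_{ik}=f_{ki}$ on the closed simplex, $t_0>0$, and positive weak solutions $u^\alpha$, $\alpha\in[-1,1]$, of (1) on $(-\frac\pi2,\frac\pi2)\times[-t_0,t_0]$ with the following properties.*

1. *Each $u^\alpha$ is smooth on the closed rectangle except at $(0,0)$.*
2. *$\|\partial_xu^\alpha(t)\|_\infty\asymp|t|^{-1/2}$, and $u^\alpha(\cdot,0)$ is discontinuous at $0$.*
3. *The solutions coincide for $t\le0$ and are pairwise distinct at every $t>0$.*

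Adding dummy variables gives Theorem 2 in every dimension. Thus the global regularity theorem of [5] does not extend to general composition-dependent frictions. I do not settle whether smooth solutions can blow up for *constant* frictions with $N\ge4$, or within the general Darken class.

### Idea of Theorem 1

When $f_{23}$ is small, species 2 and 3 interdiffuse quickly. Their flux carries species 1 along and is obstructed by it. A planar front in species 1 is therefore subject to viscous fingering [19].

We choose layered data so that the fast flux arrives in pulses, at times of order $\Lambda^{-2j}$. Each pulse amplifies a small dipole perturbation of the front by a huge factor. The amplified perturbation then dissipates, but its quadratic flux has a definite sign and leaves a new dipole, $\Lambda$ times wider, for the next pulse. The induced map on dipole strengths is essentially $m\mapsto m^2/m_*$. A shooting argument finds orbits that stay near $m_*$ all the way back to $t=0$.

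Inverse cascades were used to prove non-uniqueness for the Navier–Stokes equations in [10, 9]; see also the cascade construction in [14]. No result of those papers is used here.

### Standard tools

After elimination of the fluxes, (1) reads $u_t=\operatorname{div}(A(u)\nabla u)$, where $A$ is smooth and has positive spectrum on the simplex [2]. We use the following local theory [11, Theorems 1 and 2], with $A$ modified away from the simplex. On $\mathbb T^2$, data in $H^2$ generate a unique solution in $C_tH^2\cap L^2_tH^3$. This solution depends continuously on the data and persists while its $H^2$ norm is bounded.

We also use interior Schauder estimates, which bound all derivatives of a Hölder continuous solution, and Nash's isometric embedding theorem [18].

## 2. A planar solution and its perturbations

Sections 2–5 prove Theorem 1. It suffices to take $d=2$. By parabolic scaling, the side length of the square is irrelevant.

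### 2.1 Normal form

Exchanging the labels 2 and 3 if necessary, and rescaling time, assume
$$f_{13}=1,\qquad f_{12}=f>1,\qquad f_{23}=\mu^4 .$$
Put $a=(f-\mu^4)\mu^{-4}u_1$ and $b=(f-1)u_2$, and let $J,W$ be the fluxes of $a,b$. Eliminating species 3 gives
$$-\nabla a=(1+b)J-aW,\qquad -\mu^{-4}\nabla b=(1+a)W-bJ .$$
With $P=1+b$ and $\theta=a/P$, system (1) becomes
$$
\begin{aligned}
&P_t+\operatorname{div}W=0,\qquad P\theta_t+W\cdot\nabla\theta=\operatorname{div}\big(P^{-1}\nabla(P\theta)\big),\\
&(1+\theta)W=-\mu^{-4}\nabla P-(1-P^{-1})\nabla(P\theta).
\end{aligned}\tag{3}
$$
If $\theta$ and $P-1$ are positive and small, then $u$ lies in the open simplex.

### 2.2 Parameters

We first choose $T$ large and then $\mu$ small. Set
$$
G=e^T,\quad \Lambda=G^{1/100},\quad \eta=\Lambda^{-1/3},\quad t_1=T^{-1},\quad t_2=2T^4,\quad t_3=\Lambda^2t_1,\quad I=[t_1,t_3].
$$
Let $L\ge\mu^{-3}$ and $\kappa=1-2\mu T$. We work on $Q_L=(-\kappa L,\kappa L)\times(-L,L)$, with points $y=(x,z)$ and vertical unit vector $\mathbf e=(0,1)$.

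All estimates are uniform in $L$. We use the following conventions.

- $C$ and $c$ are positive absolute constants, and $\|\cdot\|$ is the $L^2$ norm.
- $\Pi$ is a quantity of the form $CT^C$, which may change from line to line. For large $T$ it is smaller than any fixed positive power of $\Lambda$.
- $O(\cdot)$ and $o(1)$ refer to $\mu\to0$ with $T$ fixed.

### 2.3 The planar solution

For solutions depending only on $(x_2,t)$, use the mass coordinate $z$ given by $dz=P\,dx_2-W_2\,dt$. Write
$$\theta=\mu\rho,\qquad \tau=P^{-1}=1-\mu\beta,\qquad w=-\mu W_2/P .$$
Then (3) becomes
$$
\rho_t=(\rho/\tau)_{zz},\qquad \mu^2\beta_t=w_z,\qquad (1+\mu\rho)w=\mu^{-2}\tau^{-2}\beta_z+\mu^3\beta\,(\rho/\tau)_z .\tag{4}
$$
On $(-L,L)$ prescribe
$$
\rho^0=2-\operatorname{sgn}z,\qquad \beta^0=2T+T\operatorname{sgn}(z)\sum_{j\in\mathbb Z}\mathbf 1_{[\Lambda^j,\,e^{\pi/2}\Lambda^j]}(\mu^2|z|).
$$
Extend these data to $\mathbb R$ by even reflection at $\pm L$. Let $\bar\rho=e^{t\partial_z^2}\rho^0$ and $\bar\beta=e^{\mu^{-4}t\partial_z^2}\beta^0$. Define
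$$
[F]=\sup_{t>0}\sqrt t\,\|F(\sqrt t\,\cdot,t)\|_{C^{7/2}(\mathbb R)},\qquad
\|(\rho,\beta)\|_*=\|\rho\|_\infty+\|\beta\|_\infty+[\rho_z]+[\mu^{-2}\beta_z].
$$

**Lemma 3.** *System (4) has a solution with these data and reflection symmetries such that $\|(\rho-\bar\rho,\beta-\bar\beta)\|_*=o(1)$. The function $(\rho,\beta)(\Lambda z,\Lambda^2t)$ is the corresponding solution for the length $L/\Lambda$.*

*Proof.* For $0<\epsilon\le1$, the function $D=\epsilon^{-1}\int_0^te^{\epsilon^{-2}(t-s)\partial_z^2}F_z\,ds$ satisfies
$$\|D\|_\infty+[\epsilon^{-1}D_z]\le C(1+|\log\epsilon|)\,[F].\tag{5}$$
By scaling it suffices to check this at $t=1$. The sup norm is at most $C[F]\int_0^1(1-s)^{-1/2}s^{-1/2}ds$. For $\epsilon^{-1}D_z$, consider the operator $\epsilon^{-2}\partial_z^2e^{\epsilon^{-2}(1-s)\partial_z^2}$ on three ranges of $s$.

- For $s<\frac12$ it is bounded from $L^\infty$ to $C^{7/2}$.
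- For $\frac12<s<1-\frac{\epsilon^2}2$ its norm on $C^{7/2}$ is at most $C/(1-s)$. This gives the logarithm.
- On the remaining interval, rescale time by $\epsilon^2$ and apply the spatial Schauder estimate for the heat equation.

Now write (4) as
$$\rho_t-\rho_{zz}=F_z,\qquad \beta_t-\mu^{-4}\beta_{zz}=\mu^{-2}\tilde F_z,$$
where $F=\mu(\rho\beta/\tau)_z$ and $\tilde F=w-\mu^{-2}\beta_z$. We have $\|(\bar\rho,\bar\beta)\|_*\le CT$. On the unit ball around $(\bar\rho,\bar\beta)$, the maps $F,\tilde F$ have size and Lipschitz constant $O(\mu)$ in the norm $[\cdot]$. By (5) with $\epsilon=1$ and $\epsilon=\mu^2$, Duhamel's formula defines a contraction. Its fixed point lies at distance $O(\mu|\log\mu|)$ from $(\bar\rho,\bar\beta)$.

The last assertion follows from uniqueness of the fixed point and the dilation invariance of the data. ∎

Since $\int_{-L}^L\tau\,dz=2\kappa L$, the map $(x,z)\mapsto\big(x,-\kappa L+\int_{-L}^z\tau\big)$ takes $Q_L$ onto a fixed square. It turns $(\rho,\beta)$ into a no-flux solution $\bar u$ of (1) for $t>0$. This solution has values in a compact subset of the open simplex, because $\rho\ge\frac12$ and $\beta\ge T/2$.

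The entropy is bounded, so (2) gives $\nabla\bar u\in L^2_{t,x}$ down to $t=0$. Hence $(\rho,\beta)\in L^2_tH^1\cap H^1_t(H^1)'$. The data are attained weakly by Duhamel's formula, and therefore also in $L^2$. Thus $\bar u$ is a positive weak solution whose datum $u^0$ has property 1 of Theorem 1.

Put $\bar g=-\bar\rho_z$ and $\bar w=\mu^{-2}\bar\beta_z$, and define
$$
g(z,t)=\frac{e^{-z^2/4t}}{\sqrt{\pi t}},\qquad
\omega(t)=\frac T{\sqrt{\pi t}}\sum_{j\in\mathbb Z}\Big(e^{-\Lambda^{2j}/4t}-e^{-e^{\pi}\Lambda^{2j}/4t}\Big)>0 .
$$
These are the whole-line versions of $\bar g$ and $\bar w(0,t)$. Since $\mu^2L\to\infty$, the heat kernel formula gives, for $t\in I$ and $|z|\le L$,
$$
\begin{gathered}
|\bar w|,\ \omega\le Tt^{-1/2},\qquad \|\bar w\|_{C^3_z}+\|\bar g\|_{C^3_z}+\|\bar g\|_{L^2_z}+|\bar w_t|\le\Pi,\\
|\bar w-\omega|\le o(1)(1+|z|),\qquad |\bar g-g|=o(1).
\end{gathered}\tag{6}
$$
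By Lemma 3, the functions $w-\bar w$, $\rho_z+\bar g$ and $\tau-1$ are $o(1)$ in $C^3_z$, uniformly on $I$.

### 2.4 Perturbation equations

From now on $\rho,\tau,w$ belong to the planar solution. We describe any other solution of (3) in the coordinates $(x,z)\in Q_L$ of the planar solution. Write
$$
\theta=\mu(\rho+\sigma),\qquad n=\tau P=1+\mu^2q,\qquad p=\mu^{-2}q,\qquad V=(\tau W_1,\;W_2+\mu^{-1}wP),
$$
and let $M=\operatorname{diag}(\tau,\tau^{-1})$. Changing variables in (3) and subtracting the planar equations gives exactly
$$
\begin{aligned}
\mu^2q_t+\operatorname{div}V&=0,\\
n\sigma_t+\mu^2q\rho_t+V\cdot\nabla(\rho+\sigma)&=\operatorname{div}\big(M[\nabla\sigma-\sigma\nabla\log\tau+(\rho+\sigma)\nabla\log n]\big),\\
(1+\theta)V&=Pw\sigma\mathbf e-\tau^{-1}M\nabla p\\
&\quad-\mu M\big[(1-P^{-1})\nabla(P(\rho+\sigma))-n(1-\tau)\nabla(\rho/\tau)\big].
\end{aligned}
$$
The last bracket vanishes when $\sigma=q=0$.

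We always take $\sigma,q$ even in $x$. We extend them to a torus by even reflection in the sides of $Q_L$, and Sobolev spaces refer to this extension. These symmetries are preserved, by local uniqueness.

Suppose that $\|\sigma\|_{H^2}+\|q\|_{H^2}\le1$. The space $H^2$ is an algebra that multiplies $H^1$, and $\nabla q=\mu^2\nabla p$. The equations therefore take the form
$$
\mu^2q_t+\operatorname{div}V=0,\qquad V=\bar w\sigma\mathbf e-\nabla p+E_2,\qquad \sigma_t+V\cdot\nabla\sigma=\Delta\sigma+\bar gV_2+E_1,\tag{7}
$$
where
$$
\|E_1\|_{H^1}+\|E_2\|_{H^2}\le o(1)\,\mathcal N,\qquad \mathcal N:=1+\|\sigma\|_{H^3}+\|\nabla p\|_{H^2}.\tag{8}
$$

## 3. The linear amplifier

Let $\mathbb P$ be the Leray projection on $Q_L$, and put $K\phi=\mathbf e\cdot\mathbb P(\phi\mathbf e)$. The operator $K$ is self-adjoint and $0\le K\le1$. Explicitly, $\mathbb P(\phi\mathbf e)=(-\psi_z,\psi_x)$, where $\Delta\psi=\phi_x$ and $\psi=0$ on $\partial Q_L$.

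Let $U(t,s)$ be the propagator, on functions even in $x$, of the Neumann problem
$$\phi_t=\Delta\phi+\omega gK\phi .$$
Let $H_t(y,y')$ be the Neumann heat kernel of $Q_L$. Define the dipoles
$$h_t=\partial_{z'}H_t(\cdot,0),\qquad h=h_{t_1}.$$
Then $\|h\|\asymp T$ and $\|h\|_{H^2}+\||y|h\|\le\Pi$. Moreover, $\Lambda^3h_{t_3}(\Lambda\,\cdot)$ is the function $h$ of the rectangle $Q_{L/\Lambda}$.

Finally put
$$\gamma=\frac{\omega}{\sqrt{\pi t}},\qquad \Gamma(t)=\int_{t_1}^t\gamma,\qquad \phi(t)=U(t,t_1)h,\qquad \Psi=\mathbb P(\phi\mathbf e).$$

**Lemma 4.** *The following hold for $t_1\le s\le t\le t_3$.*

**(a)** *$\|U(t,s)\|\le e^{\Gamma(t)-\Gamma(s)}$ and $e^{\Gamma(t_3)}\le2G$. If $t\ge t_2$, then $\|U(t,s)\|\le C$.*

**(b)** *Let $s\le t_2$. Let $F\in H^1$ satisfy $F\cdot\nu=0$, with $F_1$ odd and $F_2$ even in $x$. Then*
$$\Big\|U(t_3,s)\operatorname{div}F+h_{t_3}\int F_2\Big\|\le\Pi\Lambda^{-2}\int\big(\Lambda^{-1/2}+\min(1,|y|/\Lambda)\big)|F|\,dy .$$

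**(c)** *If $t\le t_2$, then $\|(1+|y|)\phi\|+\|(1+|y|)\Psi\|\le\Pi G$.*

**(d)** *The number $\mathcal I=\int_{t_1}^{t_2}\omega\langle\phi,K\phi\rangle\,dt$ satisfies $\Lambda^{-1/20}G^2\le\mathcal I\le\Pi G^2$.*

*Proof.* Expand in the orthonormalized modes $\cos kx$, $k\in\frac\pi{\kappa L}\mathbb N_0$. On mode $k$, the operator $K$ acts as $K_k=k^2(k^2-\partial_z^2)^{-1}$, with Dirichlet conditions at $\pm L$. The explicit Green function gives
$$0\le K_k(z,z')\le\tfrac k2e^{-k|z-z'|},\qquad|\partial_{z'}K_k(z,z')|\le k^2.\tag{9}$$

**(a)** The first bound is the $L^2$ energy estimate. Write $\gamma=\sum_j\gamma_j$ according to the sum defining $\omega$. Then:

- $\int_0^\infty\gamma_0=T$, by Frullani's formula;
- $\gamma_j\le CT\Lambda^{2j}t^{-2}$ for $j\le0$;
- $\int_0^{t_3}\gamma_j\le C\Lambda^{2-2j}e^{-T/4}$ for $j\ge1$.

It follows that
$$\Gamma(t_3)\le T+\log2,\qquad\int_T^{t_3}\gamma\le C,\qquad\int_I\|\omega g\|_{L^2_z}\,dt\le C\int_I\gamma\,t^{1/4}dt\le CT.\tag{10}$$
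By (9), $\|K_k\|_{L^2\to L^\infty}\le\sqrt k$. Hence the propagator on mode $k$ satisfies
$$\|U_k(t,s)\|\le\exp\big(CT\sqrt k-k^2(t-s)\big).\tag{11}$$
If $t-s\ge T^4$, then $T\sqrt k\le(k^2(t-s))^{1/4}$, so the right side is at most $Ce^{-k^2(t-s)/2}$. If $t\ge t_2$ and $t-s<T^4$, then $s\ge T^4$, and the second bound in (10) applies.

**(b)** Duhamel's formula gives
$$\big(U(t_3,s)-e^{(t_3-s)\Delta}\big)\operatorname{div}F=\int_s^{t_3}U(t_3,t)\,\omega gK\,e^{(t-s)\Delta}\operatorname{div}F\,dt .$$
Mode $k$ of $e^{(t-s)\Delta}\operatorname{div}F$ has the form $e^{-k^2(t-s)}(kB_1+\partial_zB_2)$, where $B_2(\pm L)=0$ and $\|B_i\|_{L^1_z}\le CL^{-1/2}\|F\|_{L^1}$. By (9), its image under $K_k$ is bounded pointwise by $Ck^2e^{-k^2(t-s)}L^{-1/2}\|F\|_{L^1}$. By (10) and (11), the Duhamel integral has norm at most
$$CT\Big(L^{-1}\sum_kk^4e^{-k^2t_3/2}\Big)^{1/2}\|F\|_{L^1}\le CTt_3^{-5/4}\|F\|_{L^1}\le\Pi\Lambda^{-5/2}\|F\|_{L^1}.$$
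For the free term, we have $e^{(t_3-s)\Delta}\operatorname{div}F=-\int\nabla_{y'}H_{t_3-s}(\cdot,y')\cdot F(y')\,dy'$ and
$$\|\nabla_{y'}H_{t_3-s}(\cdot,y')-\nabla_{y'}H_{t_3}(\cdot,0)\|\le Ct_3^{-1}\big(\min(1,|y'|t_3^{-1/2})+t_2/t_3\big).$$
Since $\int F_1=0$, the claim follows.

**(c)** By (a), $\|\Psi\|\le\|\phi\|\le CTe^\Gamma$. For a weight $\zeta$ with $|\nabla\zeta|\le1$, the energy estimate gives
$$\tfrac12\tfrac d{dt}\|\zeta\phi\|^2\le\|\phi\|^2+\|\zeta\phi\|\,\|\zeta\omega gK\phi\|.\tag{12}$$
First take $\zeta=|z|$. Since $|z|\omega g\le\Pi$ and $t_2\le\Pi$, direct integration gives $\|z\phi\|\le\Pi e^\Gamma$ on $[t_1,t_2]$.

Both $\phi$ and its stream function $\psi$ are odd in $z$. Hardy's inequality therefore gives, mode by mode,
$$k^2\|\psi_k\|^2+\|\psi_k'\|^2=k|\langle\phi_k,\psi_k\rangle|\le2k\|z\phi_k\|\,\|\psi_k'\| .$$
Thus $\|\psi\|\le\|z\phi\|$.

Now take $\zeta=|y|$ and test $\Delta\psi=\phi_x$ with $\zeta^2\psi$. This gives
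$$\|\zeta\Psi\|^2\le\|\zeta\phi\|\|\zeta\Psi\|+2\|\psi\|\big(\|\zeta\Psi\|+\|\zeta\phi\|\big),$$
and hence $\|\zeta\Psi\|\le\|\zeta\phi\|+4\|z\phi\|$. The right side of (12) is then at most
$$\gamma\|\zeta\phi\|^2+\Pi e^\Gamma\|\zeta\phi\|+\Pi e^{2\Gamma}.$$
Gronwall's inequality yields $\|\zeta\phi\|\le\Pi e^\Gamma$, which proves (c).

**(d)** The upper bound follows from (a). For the lower bound, restrict the odd functions $\phi_k$ to $(0,L)$. There the heat semigroup and $K_k$ both preserve positivity, and the modes of $h$ are nonnegative. Thus $\phi_k(t)\ge(h_t)_k\ge0$.

Let $\epsilon=10^{-5}$. Choose, in this order, absolute constants $0<t_a<t_b$, $\ell>0$ and $k_0$ such that
$$\int_{t_a}^{t_b}\gamma_0\ge(1-\epsilon)T,\qquad e^{-\ell^2/4t_a}\ge1-\epsilon,\qquad\frac{k_0^2}{k_0^2+\pi^2/\ell^2}\ge1-\epsilon .$$
For $k\in[k_0,k_0+1]$ put $S=\sin(\pi z/\ell)$ and $A_k(t)=\int_0^\ell\phi_kS\,dz$.

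Every nonnegative function $v$ satisfies $\int_0^\ell v''S\ge-(\pi/\ell)^2\int_0^\ell vS$. Taking $v=K_k\phi_k$ gives $\int_0^\ell SK_k\phi_k\ge(1-\epsilon)A_k$. Taking $v=\phi_k$ then gives, for $t\ge t_a$,
$$A_k'\ge\big((1-\epsilon)^2\gamma-k^2-\pi^2/\ell^2\big)A_k .$$
Also $A_k(t_a)\ge cL^{-1/2}$, since $\phi_k(t_a)\ge(h_{t_a})_k$. Hence, for $t\in[t_b,t_b+1]$,
$$\langle\phi_k,K_k\phi_k\rangle\ge\|K_k\phi_k\|^2\ge cA_k^2\ge cL^{-1}e^{2(1-\epsilon)^3T}.$$
There are at least $cL$ such modes, and $\omega\ge c$ on this time interval. Therefore $\mathcal I\ge ce^{2(1-\epsilon)^3T}\ge\Lambda^{-1/20}G^2$ for large $T$. ∎

## 4. One stage of the cascade

Call $(\sigma,q)$ a *state of size $m$* on $Q_L$ if it has the symmetries of §2.4 and
$$\|\sigma-mh\|\le\eta m,\qquad\|\sigma\|_{H^2}\le G^{-3/4},\qquad\|q\|_{H^2}\le G^{-4/5}.$$
Put $m_*=\Lambda^3G^{-2}$ and $m_\pm=\Lambda^{\pm1/10}m_*$.

**Proposition 5.** *Start at time $t_1$ from a state of size $m\in[m_-,m_+]$. Then the solution of (3) exists on $I$ and satisfies*
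$$\|\sigma\|_{H^2}+\|q\|_{H^2}\le G^{-1/2}\quad\text{on }I,\qquad\int_I\mathcal N^2\,dt=O(1).\tag{13}$$
*The pair $(\sigma,q)(\Lambda\,\cdot,t_3)$ is a state of some size $m'$ on $Q_{L/\Lambda}$. The number $m'$ depends continuously on the initial state. Moreover, $m'<m_-$ if $m=m_-$, and $m'>m_+$ if $m=m_+$.*

*Proof.* In Steps 1–3 we work on the maximal subinterval of $I$, starting at $t_1$, on which the first bound in (13) holds. On it, $u$ stays in the open simplex and (7)–(8) apply.

**Step 1: energy inequalities.** Differentiate the first equation of (7) $j$ times and test with $\nabla^jp=\mu^{-2}\nabla^jq$. For $j=0,1,2$ this gives
$$\tfrac d{dt}\|\nabla^jq\|^2+\|\nabla^{j+1}p\|^2\le\Pi\|\sigma\|_{H^j}^2+o(1)\mathcal N^2.\tag{14}$$
Since $\|V\cdot\nabla\sigma\|_{H^1}+\|\bar gV_2\|_{H^1}\le\Pi\|V\|_{H^2}$, the equation for $\sigma$ gives
$$\tfrac d{dt}\|\sigma\|^2_{H^2}+c\|\sigma\|_{H^3}^2\le\Pi\big(\|\nabla p\|_{H^2}^2+\|\sigma\|_{H^2}^2\big)+o(1)\mathcal N^2 .$$
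Add a sufficiently large multiple $\Pi_0=CT^C$ of the inequalities (14), and interpolate $H^2$ between $L^2$ and $H^3$. For $\mathcal E=\|\sigma\|_{H^2}^2+\Pi_0\|q\|_{H^2}^2$ we obtain
$$\mathcal E'+c\big(\|\sigma\|_{H^3}^2+\|\nabla p\|_{H^2}^2\big)\le\Pi\|\sigma\|^2+o(1).\tag{15}$$
In particular, $\int\mathcal N^2=O(1)$ and $\int\|\sigma_t\|^2_{H^1}=O(1)$.

**Step 2: the flux is nearly incompressible.** Put $V^0=\mathbb P(\bar w\sigma\mathbf e)$ and $F=\sigma V^0$. We claim that
$$\sigma_t=\Delta\sigma+\omega gK\sigma-\operatorname{div}F+\mathcal R,\qquad\int\|\mathcal R\|\,dt=o(1).\tag{16}$$
Let $Y=(1-\mathbb P)(\bar w\sigma\mathbf e)-\nabla p$, so that $V=V^0+Y+E_2$. The field $Y$ is a gradient, is $O(1)$ in $L^2_tH^2$, and solves
$$\mu^4Y_t=\nabla\operatorname{div}(Y+E_2)+\mu^4(1-\mathbb P)\,\partial_t(\bar w\sigma\mathbf e).$$
Test with $(t-t_1)Y$ and use $\|\operatorname{div}Y\|=\|\nabla Y\|$. By (6), (8) and Step 1,
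$$\int(t-t_1)\|\nabla Y\|^2dt=o(1).$$
Together with the $L^2_tH^2$ bound near $t_1$, this gives $\int\|\nabla Y\|\,dt=o(1)$.

The remainder in (16) is
$$\mathcal R=E_1+(\bar g\mathbf e-\nabla\sigma)\cdot(Y+E_2)+(\bar g-g)K(\bar w\sigma)+gK\big((\bar w-\omega)\sigma\big).$$
The terms containing $E_1$, $E_2$ or $\bar g-g$ are $o(1)$ in $L^1_tL^2$, by (6) and (8). Since $Y\cdot\nu=0$, the one-dimensional Agmon inequality in $z$ and Ladyzhenskaya's inequality give
$$\|\bar gY_2\|+\|Y\cdot\nabla\sigma\|\le O(1)\,\|Y\|^{1/2}\|\nabla Y\|^{1/2}.$$
The time integral of the right side is $o(1)$.

For the last term, fix $R$ and split $\sigma$ at $|z|=R$. The inner part contributes $o(1)$, by (6). For the outer part, (9) shows that
$$\|\mathbf 1_{|z|<R/2}\,K_k\,\mathbf 1_{|z|>R}\|_{L^2\to L^\infty}\le\sqrt k\,e^{-kR/2}\le R^{-1/2}.$$
Also $\sup_{|z|>R/2}g\to0$ as $R\to\infty$, uniformly on $I$. Thus $\|gK\mathbf 1_{|z|>R}\|_{L^2\to L^2}\to0$ as $R\to\infty$, uniformly in $\mu$ and $L$. This proves (16).

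**Step 3: existence on $I$.** Since $\operatorname{div}V^0=0$, the $L^2$ estimate for (16) gives
$$\|\sigma(t)\|\le CTm\,e^{\Gamma(t)}\le G^{-19/20}.\tag{17}$$
The right side of (15) therefore has integral at most $G^{-9/5}$. Hence
$$\sup_t\mathcal E+\int\big(\|\sigma\|_{H^3}^2+\|\nabla p\|_{H^2}^2\big)dt\le\Pi G^{-3/2}.\tag{18}$$
This strictly improves the first bound in (13). The solution therefore exists on all of $I$ and satisfies (13).

It also follows from (6) and (18) that
$$\|\operatorname{div}F\|\le\lambda(t)\|\sigma\|,\qquad\text{where }\lambda=\|\bar w\|_\infty\|\nabla\sigma\|_\infty\text{ and }\int_I\lambda\,dt\le G^{-2/3}.\tag{19}$$

**Step 4: the $H^2$ bounds at $t_3$.** By (14) with $j=0$ and by (17), $\|q\|\le2G^{-4/5}$ on $I$.

By (18) there is $t'\in[1,2]$ with $\|\sigma(t')\|_{H^3}+\|\nabla p(t')\|_{H^2}\le\Pi G^{-3/4}$. Interpolation with (17) gives $\|\sigma(t')\|_{H^2}\le G^{-4/5}$. Since $\nabla q=\mu^2\nabla p$, we get $\mathcal E(t')\le\Pi G^{-8/5}$. Integrating (15) from $t'$ yields
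$$\|\sigma(\Lambda\,\cdot,t_3)\|_{H^2}\le\Lambda\|\sigma(t_3)\|_{H^2}\le\Pi\Lambda G^{-4/5}\le G^{-3/4}.$$

Similarly, there is $t''\in[t_3-\mu,t_3]$ with $\|\nabla q(t'')\|^2_{H^2}=O(\mu^3)$. Integrating (14) with $j=1,2$ from $t''$ gives $\|\nabla q(t_3)\|_{H^1}=o(1)$. Hence
$$\|q(\Lambda\,\cdot,t_3)\|_{H^2}\le2\Lambda^{-1}G^{-4/5}+o(1)\le G^{-4/5}.$$

**Step 5: the new dipole.** On $[t_1,t_2]$ write $\sigma=m\phi+r$ and $V^0=m\omega\Psi+\tilde V$. Duhamel's formula, Lemma 4(a), (17) and (19) give
$$\|r\|\le e^{\Gamma}\big(\eta m+CTmG^{-2/3}+o(1)\big)\le4\eta mG .$$
By (6) and Lemma 4(c), it follows that $\|\tilde V\|\le\Pi\eta mG$. Now expand
$$F=m^2\omega\phi\Psi+m\phi\tilde V+m\omega r\Psi+r\tilde V .$$
Each of the first three terms contains a factor that is localized by Lemma 4(c). The last term has $L^1$ norm at most $\Pi\eta^2m^2G^2$. Therefore
$$\int_{t_1}^{t_2}\!\!\int\big(\Lambda^{-1/2}+\min(1,|y|/\Lambda)\big)|F|\le\Pi\Lambda^{-1/2}m^2G^2.\tag{20}$$

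Define
$$m'=\Lambda^{-3}\int_{t_1}^{t_2}\!\!\int F_2 .$$
This depends continuously on the initial state. The same expansion gives $|\Lambda^3m'-m^2\mathcal I|\le\Pi\eta m^2G^2$. By Lemma 4(d),
$$\tfrac12\Lambda^{-1/20}\Big(\frac m{m_*}\Big)^2\le\frac{m'}{m_*}\le\Pi\Big(\frac m{m_*}\Big)^2.\tag{21}$$
This proves the assertions for $m=m_\pm$. It also gives $m\le2\Lambda^{3/20}m'$.

For $t\ge t_2$ we have $\|U(t,s)\|\le C$ for all $s\le t$. Duhamel's formula, (17) and (19) then give $\|\sigma(t)\|\le CTmG^{1/3}$ on $[t_2,t_3]$. A second use of (19) gives $\int_{t_2}^{t_3}\|\operatorname{div}F\|\,dt\le m$. Consequently
$$\Big\|\sigma(t_3)+\int_{t_1}^{t_2}U(t_3,s)\operatorname{div}F\,ds\Big\|\le CTm .$$
By Lemma 4(b) and (20),
$$\|\sigma(t_3)-\Lambda^3m'h_{t_3}\|\le\Pi\Lambda^{-5/2}m^2G^2+CTm .$$
Rescaling divides the $L^2$ norm by $\Lambda$. Using (21), we obtain on $Q_{L/\Lambda}$
$$\|\sigma(\Lambda\,\cdot,t_3)-m'h\|\le\Pi\Lambda^{-9/20}m'\le\eta m'.$$
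Together with Step 4, this shows that the rescaled pair is a state of size $m'$. ∎

## 5. Proof of Theorem 1

Fix $T$ and $\mu$, and let $L_*=\mu^{-3}$. For an integer $l\ge1$, start on $Q_{\Lambda^lL_*}$ from the states $(mh,0)$, $m\in[m_-,m_+]$. Apply Proposition 5 repeatedly. This is legitimate because, by Lemma 3, rescaling takes the planar solution for $L$ to the planar solution for $L/\Lambda$.

We claim that for each $j\le l$ there is a closed interval of parameters $m$ on which the first $j$ iterated sizes lie in $[m_-,m_+]$, and on which the $j$th size is continuous and attains both $m_-$ and $m_+$. This is clear for $j=0$. If it holds for $j$, then the next size is continuous on that interval and takes values below $m_-$ and above $m_+$. The intermediate value theorem provides the next subinterval.

Take $j=l$ and undo the rescalings. We obtain a continuous one-parameter family of solutions on $Q_{L_*}\times[\Lambda^{-2l}t_1,t_1]$. Their final states have sizes covering $[m_-,m_+]$. Hence, for each $\alpha$ in the nondegenerate interval
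$$\big[\,2m_-\|h\|,\ \tfrac12m_+\|h\|\,\big],$$
one member $u^{l,\alpha}$ of the family has $\|\sigma(t_1)\|=\alpha$.

From now on constants may depend on $T$ and $\mu$, but not on $l$. On every rescaled stage, (13) and (7) bound $(\sigma,q)$ in $L^\infty_tH^2\cap H^1_tH^1$. This gives a uniform space–time Hölder bound. By interior Schauder estimates,
$$|\nabla^ju^{l,\alpha}|\le C_j\,t^{-j/2}\qquad\text{for }t\ge2\Lambda^{-2l}t_1 .$$
Undoing the scaling in (13) also gives
$$\|\sigma(t)\|+\|q(t)\|\le C\sqrt t .\tag{22}$$

As $l\to\infty$, a subsequence converges smoothly on compact subintervals of $(0,t_1]$. The limit $u^\alpha$ is a no-flux solution of (1) with values in a compact subset of the open simplex. By (22), it attains the same datum $u^0$ as $\bar u$, strongly in $L^2$. By (2), $\nabla u^\alpha\in L^2_{t,x}$. Thus $u^\alpha$ is a positive weak solution with property 3.

Since $\|\sigma(t_1)\|=\alpha>0$, these solutions differ from each other and from $\bar u$. Finally, $\sigma(t_1)$ lies within $\eta m$ of $mh$ for some $m\in[m_-,m_+]$. We have $\|h\|\asymp T$, while the $x$-average of $h$ has norm $o(1)$. Hence $u^\alpha$ depends on $x_1$. This proves Theorem 1 with $t_*=t_1$. ∎

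## 6. Proof of Theorem 2

This section is independent of Sections 2–5, and its notation is new. We first construct the solutions and then read off the frictions. The use of Nash's embedding theorem to produce singular solutions follows an idea of Tao [21].

Let $R=(x^4+t^2)^{1/4}$. Say that a function $F$ on $\mathbb R^2\setminus\{0\}$ has *degree $j$* if $F(2x,4t)=2^jF(x,t)$. Functions of degree zero are the functions on the compact surface
$$\mathcal M=(\mathbb R^2\setminus\{0\})\big/\big((x,t)\sim(2x,4t)\big).$$

### 6.1 A self-similar profile

**Lemma 6.** *There is a smooth map $m:\mathbb R^2\setminus\{0\}\to\mathbb R^n$ of degree one such that $m_t\cdot m_{xx}>0$ everywhere and $m_x$ embeds $\mathcal M$.*

*Proof.* The quadratic form
$$\mathfrak g=(4-2tR^{-2})\,dx^2+xR^{-2}\,dx\,dt+R^{-2}dt^2$$
is positive definite, and $R^{-2}\mathfrak g$ descends to a metric on $\mathcal M$. By Nash's theorem, $R^{-2}\mathfrak g=\sum_{j=1}^{n'}d\Theta_j^2$ for some smooth functions $\Theta_j$ on $\mathcal M$.

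Set $m=k^{-1}R\,(e^{ik\Theta_j})_j\in\mathbb C^{n'}$. Then $|dm|^2=\mathfrak g+n'k^{-2}dR^2$. Therefore
$$
\begin{aligned}
m_t\cdot m_{xx}&=\partial_x(m_t\cdot m_x)-\tfrac12\partial_t|m_x|^2\\
&=\partial_x\frac{x}{2R^2}+\partial_t\frac t{R^2}+\frac{n'}{k^2}R_tR_{xx}=\frac1{2R^2}+\frac{n'}{k^2}R_tR_{xx}.
\end{aligned}
$$
This is positive for large $k$, since $|R_tR_{xx}|\le CR^{-2}$.

Near any point, every smooth germ is the $x$-derivative of a function with small support, and that function extends to one of degree one. So the $x$-derivatives of degree-one functions separate points and tangent vectors of $\mathcal M$. By compactness, finitely many of them embed $\mathcal M$. Append small multiples of the corresponding functions to $m$. The strict inequality is preserved. ∎

### 6.2 Solving for the frictions

Let $S$ be a set of species with $u_i>0$ and scalar fluxes $J_i$. Suppose that the velocities $J_i/u_i$, $i\in S$, are not all equal. Then the linear map
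$$
(f_{ik})_{i,k\in S}\longmapsto\Big(\sum_{k\in S}f_{ik}(u_kJ_i-u_iJ_k)\Big)_{i\in S}\tag{23}
$$
sends symmetric arrays *onto* the vectors with sum zero. Indeed, the graph joining species of different velocities is connected. The right inverse of least norm depends smoothly on $(u,J)$.

**Lemma 7.** *Let $n\ge2$ and $c>0$. There are unit vectors $s_1,\dots,s_M$ spanning $\mathbb R^n$, with $\sum_i s_i=0$, such that the following holds. For all unit vectors $\xi,\zeta$ with $\xi\cdot\zeta\ge c$, there are $g_{ik}=g_{ki}>0$ with*
$$\sum_kg_{ik}(s_i-s_k)\cdot\xi=s_i\cdot\zeta\qquad(i=1,\dots,M).$$

*Proof.* Take a finite subset of the sphere that is symmetric under $s\mapsto-s$ and whose empirical measure is close to the uniform measure, uniformly on spherical caps. Put $v_i=s_i\cdot\xi$ and $p_i=s_i\cdot\zeta$.

By (23), the attainable vectors form an open convex cone in the space of vectors with sum zero. Suppose that $p$ is not in this cone. By separation there is a nonconstant vector $\lambda$ with
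$$(\lambda_i-\lambda_k)(v_i-v_k)\ge0\quad\text{for all }i,k,\qquad \sum_i\lambda_ip_i\le0.$$
Then some nonempty proper superlevel set $S$ of $\lambda$ has $\sum_{i\in S}p_i\le0$. This set satisfies $\{v>a\}\subset S\subset\{v\ge a\}$ for some $a$.

Choose $a_0\in(0,1)$, depending only on $c$, so that $s\cdot\xi\ge a_0$ implies $s\cdot\zeta>0$ for unit vectors $s$. There are three cases.

- If $a\ge a_0$, then every $p_i$ with $i\in S$ is positive.
- If $a\le-a_0$, then every $p_i$ with $i\notin S$ is negative, while $\sum_ip_i=0$.
- If $|a|<a_0$, then $M^{-1}\sum_{i\in S}p_i$ is uniformly close to
$$\int_{s\cdot\xi>a}s\cdot\zeta\,ds=c_n(1-a^2)^{(n-1)/2}\,\xi\cdot\zeta,$$
which is bounded below by a positive constant.

In each case $\sum_{i\in S}p_i>0$, a contradiction. ∎

Apply Lemma 7 to the directions of $m_t$ and $m_{xx}$, both of which have degree $-1$. Pointwise solutions extend locally by the smooth right inverse, and a partition of unity combines them. We obtain smooth positive symmetric functions $g_{ik}$ on $\mathcal M$ with
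$$\sum_kg_{ik}(s_i-s_k)\cdot m_t=s_i\cdot m_{xx}.\tag{24}$$
Replacing $m(x,t)$ by $m(x,ct)$ with $c>0$ small, we may assume $g_{ik}\ge1$.

### 6.3 The solutions

Use $N=M+6$ species, in groups $A,B,C$ of sizes $M,3,3$. We set
$$u_i=N^{-1}+\partial_xy_i,\qquad J_i=-\partial_ty_i,$$
with potentials $y_i$ that sum to zero within each group and vanish at $x=\pm\pi/2$. The conservation laws and boundary conditions then hold automatically.

**Group $A$ carries the singularity.** Put $y_i=\epsilon\chi(x)\,s_i\cdot m$. Here $\chi$ is smooth, $0\le\chi\le1$, $\chi=1$ on $[-\frac12,\frac12]$, and $\chi$ is supported in $(-1,1)$.

**Group $B$ records position and time.** Its first two potentials are $-c_0e^{-t}\cos x$ and $\frac12c_0e^{-4t}\sin2x$, with $c_0>0$ small. They solve the heat equation.

Write $a=e^{-t}\sin x$ and $b=e^{-4t}\cos2x=e^{-4t}-2e^{-2t}a^2$. At fixed $a$ we have $\partial_tb=-4e^{-4t}\cos^2x$. Hence $u_B$ determines $(x,t)$ continuously on the closed rectangle, and smoothly where $|x|<\pi/2$.

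**Group $C$ carries the branching.** Choose smooth functions $C_1,C_2$ on $\mathbb R$ that have no common critical point and equal $\int_{|r|}^\infty\operatorname{erfc}(r'/2)\,dr'$ for $|r|\ge1$. Put
$$w_j=\sqrt t\,C_j(x/\sqrt t)\quad(t>0),\qquad w_j=0\quad(t\le0).$$
These functions have degree one and are smooth off the origin. They solve the heat equation outside $Z=\{x^2\le t\}$, which we also regard as a closed subset of $\mathcal M$.

The sums over images
$$\tilde w_j(x,t)=\sum_{l\in\mathbb Z}(-1)^lw_j\big((-1)^l(x-l\pi),t\big)$$
vanish at $x=\pm\pi/2$. Take $t_0<\frac14$. On the rectangle, $\tilde w_j-w_j$ is smooth, solves the heat equation, and vanishes for $t\le0$. For $t_0$ small, the vector $\partial_x(\tilde w_1,\tilde w_2)$ stays away from zero on $Z$. The first two potentials of group $C$ are $\epsilon'\alpha\tilde w_1$ and $\epsilon'\alpha\tilde w_2$.

### 6.4 The frictions along the solutions

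Write $f_{ik}=1+\tilde f_{ik}$. The last relation in (1) becomes
$$\sum_k\tilde f_{ik}(u_kJ_i-u_iJ_k)=(\partial_t-\partial_x^2)y_i.\tag{25}$$
This is linear in $\tilde f$. We solve it as $\tilde f=\chi f'+f''+f'''$, taking first $\epsilon$ and then $\epsilon'$ small.

1. Ignore the cutoff $\chi$ at first. By (24), the positive array $Ng_{ik}-N/M$ on $A\times A$ solves the equations of group $A$ up to an error $O(\epsilon^2/R)$ with sum zero. The right inverse of (23) removes this error by a correction of size $O(\epsilon)$. This gives an exact positive solution $f'$, which is a smooth function on $\mathcal M$.

2. With the cutoff, $\chi f'$ leaves an error $O(\epsilon)$ in group $A$. The error has sum zero and is supported in $\frac12\le|x|\le1$. There $J_B$ is nonzero and independent of $\epsilon$. The right inverse on $A\cup B$ removes the error by a smooth array $f''(x,t)=O(\epsilon)$.

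3. The right side of (25) vanishes in group $B$. In group $C$ it is $O(\epsilon'/R)$, has sum zero, and is supported in $Z$. On $Z$ we have $\chi=1$ and $|RJ_A|\ge c\epsilon$. The right inverse on $A\cup C$ accounts for this term by an array $f'''$ that is supported in $Z$ and tends to zero uniformly as $\epsilon'\to0$.

Thus (25) holds with $f_{ik}\ge\frac12$.

Let $\xi\in\mathcal M$ be the class of $(x,t)$. The function $R\,\partial_t(\tilde w_j-w_j)$ is smooth in $(x,t)$, because $\tilde w_j-w_j$ is flat at the origin. The construction therefore gives
$$f_{ik}=\Phi_{ik}(\xi,x,t,\alpha)$$
with $\Phi$ smooth in all its arguments. It is independent of $\alpha$ for $\xi\notin Z$, and along the solutions $f_{ik}=1$ for $|x|\ge1$.

### 6.5 The frictions are functions of the composition

Let $\mathcal K$ be the closure of the set of values of all the $u^\alpha$. It is a compact subset of the open simplex. Fix $\bar u\in\mathcal K$, and let $(\bar x,\bar t)$ be the point recorded by $\bar u_B$.

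If $|\bar x|>1$, then $f_{ik}=1$ at all values near $\bar u$. Otherwise, the following hold at values near $\bar u$.

- The point $(x,t)$ is a smooth function of $u_B$.
- If $(\bar x,\bar t)\ne0$, then $\xi$ is a smooth function of $(x,t)$. If $(\bar x,\bar t)=0$, then $\xi$ is a smooth function of $u_A$, because $m_x$ is an embedding and the $s_i$ span $\mathbb R^n$.
- If the value of $\xi$ at $\bar u$ lies in $Z$, then $\alpha$ is a smooth function of $(u_C,\xi,x,t)$, because $\partial_x(\tilde w_1,\tilde w_2)\ne0$ there. If it does not, $\Phi$ is locally independent of $\alpha$.

So near each point of $\mathcal K$, the frictions are the restriction of smooth positive symmetric functions of $u$. Combine these by a partition of unity, using the constant $1$ away from $\mathcal K$. This gives one smooth positive friction law on the closed simplex for which every $u^\alpha$ solves (1) off the origin.

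Finally, $|\partial_xu|+|J|\le C/R$, which is square integrable, and $u\in C_tL^2$ by dominated convergence. Hence each $u^\alpha$ is a positive weak solution across the origin.

Property 1 holds by construction. Property 2 holds because $m_{xx}$ has degree $-1$ and never vanishes, while $m_x(\cdot,0)$ is nonconstant and periodic in $\log|x|$. Property 3 follows from the definition of group $C$. ∎
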